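\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}

\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Un}{\mathrm{U}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Gen}{\mathcal{S}}
\newcommand{\Rel}{\mathcal{R}}
\newcommand{\hs}[1]{\Vert #1\Vert_{2}}
\newcommand{\Proof}{\noindent\textsl{Proof}: }
\newcommand{\QED}{\hfill$\Box$\par\vspace{2mm}}

\title{\bf Symplectic Actions of Deligne's Central Extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for $g\geq4$ the inverse image of $\Sp(2g,\ZZ)$ in the universal cover of $\Sp(2g,\RR)$ has no faithful symplectic action on any compact manifold. The elements which act trivially in all such actions are exactly those which die in all finite quotients. Nothing is assumed about the dimension, the topology or the class of the symplectic form, and the actions need not be Hamiltonian. In particular the obstruction extends to volume preserving contact actions. The proof replaces the action by a sequence of unitary matrices which satisfy the relations of the group up to a negative power of their size.
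\end{abstract}

\section{Introduction}

According to the Zimmer program \cite{Fisher}, the volume preserving actions of a higher rank lattice on compact manifolds should be built from algebraic examples. A natural test of this expectation is provided by lattices which are not linear. The best known one is the inverse image $G_g$ of $\Sp(2g,\ZZ)$ in the universal cover of $\Sp(2g,\RR)$,
\begin{equation}
1\longrightarrow\langle z\rangle\cong\ZZ\longrightarrow G_g\longrightarrow\Sp(2g,\ZZ)\longrightarrow1\,.
\end{equation}
Deligne \cite{Deligne} discovered that $G_g$ is not residually finite. For $g\geq3$ the element $z^2$ dies in every finite quotient, and hence in every finite-dimensional representation, while $z$ does not \cite{FunarPitsch}. The question is whether $z^2$ can act nontrivially on a compact manifold while the whole group preserves a volume, or a symplectic form. Without an invariant structure it can, for instance on a finite cover of the Lagrangian Grassmannian. To our knowledge both versions of the question have been open.

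The solution of Zimmer's conjecture \cite{BFH} concerns manifolds whose dimension is small compared with the rank. Polterovich's results on Hamiltonian actions \cite{Polterovich} need topological hypotheses such as $\pi_2=0$. The method of Fisher and Silberman \cite{FisherSilberman} works in all dimensions, but it forces every volume preserving action to be finite, whereas $G_g$ acts on the torus $T^{2g}$ with infinite image. The work closest to ours is that of Charles and Polterovich \cite{CharlesPolterovich}, to whom the idea of obstructing group actions by quantization is due. They treat Hamiltonian actions on K\"ahler manifolds with integral class and a parity condition on $c_1$. They exclude certain central extensions of $p$-adic lattices, which were known not to be approximable in Schatten norms \cite{DGLT,LubotzkyOppenheim}. Concerning approximations of $G_g$ itself let us mention the conditional result \cite{Dogon} on hyperlinearity and the recent preprint \cite{Permutation} on non-soficity. Neither will be used.

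In this article we settle the symplectic version of the question for all $g\geq4$: \emph{in every smooth symplectic action of $G_g$, or of a subgroup of finite index, on a compact manifold, $z^2$ acts as the identity} (proposition \ref{main}). The exponent $2$ is optimal.

Section 2 collects the facts about $G_4$ which we need and proves an effective form of Deligne's relation. In sections 3 and 4 we turn a symplectic action into unitary $D\times D$ matrices which satisfy the relations up to $O(D^{-c})$. Diophantine approximation takes the place of the usual integrality condition, and bounded cohomology that of the parity condition. In section 5 we show that at this rate of approximation the unipotent elements have rational spectrum with denominators at most $D^2$. Section 6 combines this with the relation of section 2.

We use the following conventions. Manifolds and actions are smooth. A compact symplectic manifold may be disconnected and may have a boundary. On matrices $\tau$ is the normalized trace and $\hs{A}:=\tau(A^*A)^{1/2}$. A resolution is a finite family of orthogonal projections with sum $1$. The distance from $\theta\in\RR/\ZZ$ to $0$ is written $\Vert\theta\Vert$. The letters $c,C$ stand for positive constants which may change from line to line.

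\section{The group and a short relation}

The standard embedding $\Sp(8,\RR)\subseteq\Sp(2g,\RR)$ is an isomorphism on fundamental groups, so that it will be enough to study $G:=G_4$. In this section we describe $G$ by generators and relations and list the known results on it which enter the proof. We then write $z^2$ as a short product of conjugates of any given power of an elementary matrix.

The root system $C_4$ has the short roots $\pm\varepsilon_i\pm\varepsilon_j$ and the long roots $\pm2\varepsilon_i$. For a commutative ring $R$ its Steinberg group $\St(R)$ is generated by symbols $x_\alpha(t)$, $t\in R$, subject to additivity in $t$ and to Chevalley's commutator relations for non-opposite roots \cite{Stein}. It maps to $\Sp(8,R)$. The root elements of the $\varepsilon_i+\varepsilon_j$, $i\leq j$, commute, and so do those of the negatives of these roots. For a symmetric $4\times4$ matrix $X$ let $x(X)$ and $y(X)$ be the products of such elements which map to
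$\left(\begin{smallmatrix}1&X\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\X&1\end{smallmatrix}\right)$.
The roots $\varepsilon_i-\varepsilon_j$ give a homomorphism $\iota$ from the Steinberg group $\St_4(R)$ of $\SL_4$ to $\St(R)$, covering $A\mapsto\mathrm{diag}(A,A^{-T})$. If $\tilde A\in\St_4(R)$ lies over $A$, the commutator relations yield
\begin{equation}\label{levi}
\iota(\tilde A)\,x(X)\,\iota(\tilde A)^{-1}=x(AXA^T)\,,\qquad
\iota(\tilde A)\,y(X)\,\iota(\tilde A)^{-1}=y(A^{-T}XA^{-1})\,.
\end{equation}
The elements $\sigma_i:=x(E_{ii})y(-E_{ii})x(E_{ii})$ commute with each other, and conjugation by $\sigma_i$ permutes the root elements as it does in the matrix group \cite{Stein}. We put $\sigma:=\sigma_1\sigma_2\sigma_3\sigma_4=x(1)y(-1)x(1)$.

Connected unipotent subgroups of $\Sp(8,\RR)$ lift uniquely to the universal cover, which gives a homomorphism $\St(\ZZ)\to G$. It sends $\sigma_i$ to the end point of the lifted quarter turn in the $i$-th symplectic plane, and thus $\sigma_i^4$ to the generator $z$. By Behr's theorem \cite{Behr}, $\Sp(8,\ZZ)$ is the quotient of $\St(\ZZ)$ by the central element $\sigma_1^4$. We may therefore identify $G$ with $\St(\ZZ)$. Since $\pi_1(\SL(4,\RR))$ is finite, $\iota:\St_4(\ZZ)\to G$ factors through $\SL(4,\ZZ)$. Counting the winding number of the determinant on $\Un(4)$ we get
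\begin{equation}\label{zsquare}
z^2=(\sigma_1\sigma_2)^4=\sigma^2\iota(-1)\,.
\end{equation}
We call $e_{ij}:=x_{\varepsilon_i-\varepsilon_j}(1)$ the elementary elements of $G$.

Fix a finite presentation $\langle\Gen\mid\Rel\rangle$ of $G$ with one letter for each of the elements $x_\alpha(\pm1)$. As the inverse of a letter is represented by another letter, we can assume that all relators are positive words. The word length is denoted by $|\cdot|$. We shall use the following facts.
\begin{enumerate}
\item[(G1)] $|x_\alpha(t)|\leq C\log(2+|t|)$. For $e_{ij}^t$ this holds inside $\SL(4,\ZZ)$ \cite{LMR}. All short roots are conjugate, and for a long root $x_\alpha(2t)$ is a commutator of short root elements with parameters $t$ and $\pm1$.
\item[(G2)] A word of length $L\geq2$ which represents $1$ is, in the free group, a product of at most $L^C$ conjugates of relators or their inverses by words of length at most $L^C$. Indeed, irreducible nonuniform lattices in centre-free semisimple groups without compact factors and of rank at least $3$ have quadratic Dehn function \cite[Theorem 1.1]{LeuzingerYoung}. This applies to $G$ modulo its centre. A van Kampen diagram bounds the conjugating words, and collecting the central letters takes polynomially many further relations.
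\item[(G3)] $G$ has property (T) \cite[Section 1.7]{BHV}. Hence $H^1(G,E)=0$ for every orthogonal representation $E$ \cite[Theorem 2.12.4]{BHV}. Moreover, for
\begin{equation}\label{laplace}
\Delta:=\frac1{4|\Gen|}\sum_{s\in\Gen}(1-s)^*(1-s)
\end{equation}
there is a $\lambda\in(0,1)$ such that $\Delta^2-\lambda\Delta$ is a finite sum of elements $\xi^*\xi$ in the group algebra $\RR[G]$ \cite{Ozawa}.
\item[(G4)] For every separable orthogonal representation $E$ the second bounded cohomology satisfies $\dim H^2_b(G,E)=\dim E^G$. For $\Sp(8,\ZZ)$ this is a case of \cite[Theorem 1.4]{MonodShalom}, and $H^2_b(G,E)=H^2_b(\Sp(8,\ZZ),E^{\langle z\rangle})$ because $\langle z\rangle$ is amenable \cite[Corollary 7.5.10]{Monod}.
\end{enumerate}
We also need one computation from algebraic $K$-theory. Let $O:=\ZZ[\vartheta]$, $\vartheta^2-\vartheta+2=0$, be the Euclidean ring of integers of $\QQ(\sqrt{-7})$. Tate \cite{Tate} showed that $K_2(O)$ is generated by the symbol $\{-1,-1\}$, and by stability \cite{Kallen} $K_2(O)$ is the kernel of $\St_4(O)\to\SL(4,O)$. So this kernel lies in the image of $\St_4(\ZZ)$.

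\begin{lemma}\label{short}
There is a constant $C$ such that for every $N\geq2$ the element $z^2$ is a product of at most $C$ elements $\gamma e_{12}^{\pm N}\gamma^{-1}$ with $|\gamma|\leq C\log N$.
\end{lemma}
\Proof Let $\mathbf G$ be the group of sequences $(\gamma_N)_{N\geq2}$ in $G$ with $|\gamma_N|=O(\log N)$, and let $\mathbf K$ be the normal closure of $(e_{12}^N)_N$. We have to show that the constant sequence $z^2$ lies in $\mathbf K$.

If the integers $t_N$ grow polynomially, then $(x_\alpha(t_N))_N\in\mathbf G$ by (G1). Conjugation and a commutator in a subsystem of type $A_2$ show that $(x_\alpha(Nt_N))_N\in\mathbf K$ for short $\alpha$. One more commutator gives $(x_\alpha(2Nt_N))_N\in\mathbf K$ for long $\alpha$. Hence the diagonal map $G\to\mathbf G/\mathbf K$ factors through $\St(R)$, where $R:=\prod_N\ZZ/2N$. It suffices to prove $z^2=1$ in $\St(R)$.

Write $R=R_1\times R_2$, where $R_1$ collects the odd parts and $R_2$ the $2$-parts of the rings $\ZZ/2N$. The images of $\St(R_1)$ and $\St(R_2)$ in $\St(R)$ commute. For non-opposite roots this follows from the commutator relations. The same relations express every $x_\alpha(t)$, $t\in R_2$, by root elements over $R_2$ with roots different from $\alpha$, which covers the opposite case. We can therefore treat the two factors separately.

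Modulo any odd number, and thus in $R_1$, there is a solution of $a^2+b^2=-1$. The matrix $A=\left(\begin{smallmatrix}a&b\\b&-a\end{smallmatrix}\right)$ satisfies $\det A=1$ and $AA^T=-1$. As a product of finite rings, $R_1$ has stable rank one, so that $A$ lifts to a word $\tilde A$ in the $x_{\pm(\varepsilon_1-\varepsilon_2)}(t)$. By (\ref{levi}) $\iota(\tilde A)$ conjugates $\sigma_1\sigma_2$ to its inverse. On the other hand $(\sigma_1\sigma_2)^2$ commutes with these root elements. Hence $z^2=(\sigma_1\sigma_2)^4=1$ in $\St(R_1)$.

By Hensel's lemma $O$ embeds into the $2$-adic integers. So $R_2$ is an $O$-algebra and it remains to consider $\St(O)$. Since $\vartheta^2+(1-\vartheta)^2+1^2+1^2=-1$, the matrix $A$ of left multiplication by the quaternion $(\vartheta,1-\vartheta,1,1)$ satisfies $AA^T=-1$ and $\det A=1$. It has a lift $\tilde A\in\St_4(O)$, and $\iota(\tilde A)$ conjugates $\sigma$ to $\sigma^{-1}$. As $\sigma$ normalizes $\iota(\St_4(O))$, we obtain
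\[
\sigma^{-2}=\iota(\tilde A)\cdot\sigma\iota(\tilde A)^{-1}\sigma^{-1}=\iota(\tilde B)
\]
for some $\tilde B\in\St_4(O)$ lying over $-1$. By the result on $K_2(O)$, $\tilde B$ comes from an element of $\St_4(\ZZ)$ over $-1$. Now (\ref{zsquare}) gives $z^2=1$ in $\St(O)$.
\QED

\section{Prequantization and Gaussian symbols}

From now on $G$ acts on a compact symplectic manifold $(M,\omega)$ of dimension $2n>0$, which carries its Liouville measure. We first lift the action approximately to line bundles. On their sections we then set up a calculus of operators with Gaussian kernels. It is the leading order of a well-known calculus \cite{BoutetGuillemin,Charles}, and the little we need is proved directly.

\begin{lemma}\label{prequant}
For infinitely many positive integers $k$ there are a Hermitian line bundle $L$, a unitary connection $\nabla$ of curvature $-2\pi i\Omega$ and unitary bundle maps $\hat s$ covering the $s\in\Gen$, such that uniformly on $M$
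\begin{equation}\label{pre}
\Omega=k\omega+O(k^{-c})\,,\qquad \hat s^*\nabla-\nabla=O(k^{-c})\,,\qquad \hat r=1+O(k^{-c})\quad(r\in\Rel)\,.
\end{equation}
\end{lemma}
\Proof Choose a base point $x$ in each component of $M$. To an arbitrary triple $(L,\nabla,(\hat s))$ we attach the data $(\Omega,(\alpha_s),(a_{r,x}))$. Here $\hat s^*\nabla=\nabla-2\pi i\alpha_s$, so that $d\alpha_s=s^*\Omega-\Omega$, and the $a_{r,x}$ are any real numbers such that the function $\hat r:M\to\Un(1)$ takes the value $e^{2\pi ia_{r,x}}$ at $x$. Tensor products and duals show that all these data form an additive group $\mathcal D$.

We claim that $(\omega,0,0)$ lies in the real span of $\mathcal D$. The invariant subspace of $H^2(M,\RR)$ contains $[\omega]$ and is rational. After multiplication by the order of the torsion it is spanned by invariant classes in $H^2(M,\ZZ)$, and the generators lift to the corresponding bundles. Connections on the trivial bundle supply all exact $\Omega$. So the span contains an element with first entry $\omega$, and the forms $\alpha_s$ of this element are closed. Next take the trivial bundle with the trivial connection and multiply the lifts by maps $M\to\Un(1)$. This gives data with $\Omega=0$ and arbitrary closed $\alpha_s$ with integral periods, and such forms span all closed one-forms. Finally the $a_{r,x}$ can be changed by arbitrary integers. This proves the claim.

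Write $(\omega,0,0)=\sum_{j=1}^bt_j\mathbf d_j$ with $\mathbf d_j\in\mathcal D$. By Dirichlet's theorem there are infinitely many $k$ and integers $m_j$ with $|kt_j-m_j|\leq k^{-1/b}$. A triple with data $\sum_jm_j\mathbf d_j$ satisfies the first two estimates, and the third one at the base points. The logarithmic derivative of $\hat r$ is a constant multiple of a sum of pull-backs of the $\alpha_s$, so that the third estimate holds everywhere.
\QED

In the sequel $k$ tends to infinity through these integers. The map $\hat s$ induces a unitary operator $W(s)$ on $L^2(M,L)$, and we extend $W$ multiplicatively to words. For operators on this space we write
\[
\Vert A\Vert_{(k)}:=k^{-n/2}\,(\mathrm{Tr}\,A^*A)^{1/2}\,,
\]
and $A\approx B$ means that $\Vert A-B\Vert_{(k)}=O(k^{-c})$.

By a symbol we mean a function $a(x,\xi)=f(x)e^{-q_x(\xi)}$ on $TM$, independent of $k$, where $f$ is smooth and $q_x$ is a smooth family of complex quadratic forms with positive definite real part. Symbols are closed under the fibrewise operations
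\begin{equation}\label{twisted}
(a\,\natural\,b)(\xi):=\int_{T_xM}a(\zeta)\,b(\xi-\zeta)\,e^{i\pi\omega(\xi,\zeta)}\,d\zeta\,,\qquad a^*(\xi):=\overline{a(-\xi)}\,.
\end{equation}
The group $G$ acts by push-forward on functions, on symbols and on compatible almost complex structures, and it respects (\ref{twisted}). Fix a compatible almost complex structure $J$ together with its Riemannian metric. The symbol
\begin{equation}
p_J(\xi):=e^{-\pi\omega(\xi,J\xi)/2}
\end{equation}
satisfies $p_J\,\natural\,p_J=p_J=p_J^*$.

Let $\Op(a)$ be the operator whose kernel at $(x,y)$ is
\begin{equation}
k^n\,a(x,\sqrt k\,\xi)\,P_{xy}\qquad\mbox{if}\quad \mathrm{dist}(x,\partial M)>k^{-1/4}\,,\quad y=\exp_x\xi\,,\quad|\xi|<k^{-1/3}\,,
\end{equation}
and zero otherwise. Here $P_{xy}$ is the parallel transport from $y$ to $x$ along the geodesic.

\begin{lemma}\label{calculus}
$\Op(a)$ is bounded uniformly in $k$, both in operator norm and in $\Vert\cdot\Vert_{(k)}$. We have
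\begin{equation}\label{rules}
\Op(a)\Op(b)\approx\Op(a\,\natural\,b)\,,\qquad\Op(a)^*\approx\Op(a^*)\,,\qquad W(s)\Op(a)W(s)^{-1}\approx\Op(sa)\,.
\end{equation}
For uniformly bounded functions $f$, which may depend on $k$,
\begin{equation}\label{norm}
\Vert f\,\Op(p_J)\Vert_{(k)}=\Vert f\Vert_{L^2(M)}+O(k^{-c})\,,
\end{equation}
and $f\,\Op(a)\approx\Op(a)f$ if in addition $\Vert f\Vert_{C^1}=O(k^{1/4})$.
\end{lemma}
\Proof All operators in (\ref{rules}) have kernels bounded by $Ck^ne^{-ck\,\mathrm{dist}(x,y)^2}$. Integration and Schur's test give the two norm bounds. The part of such a kernel with $x$ within $k^{-1/5}$ of $\partial M$ is $\approx0$. For the other $x$ it is enough to show that the two kernels differ by $O(k^{-c})$ times a Gaussian of this kind. The cut-off at distance $k^{-1/3}$ only causes errors of that size.

In the product put $y=\exp_x(\zeta/\sqrt k)$ and $x'=\exp_x(\xi/\sqrt k)$, and let $R:=|\xi|+|\zeta|$. In a local frame $\sqrt k\exp_y^{-1}x'=\xi-\zeta+O(k^{-1/2}R^2)$. Stokes' theorem on the geodesic triangle and (\ref{pre}) give
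\[
P_{xy}P_{yx'}=\exp\bigl(i\pi\omega(\xi,\zeta)+iO(k^{-1/2}(1+R)^3)\bigr)P_{xx'}\,.
\]
Freezing the coefficients of $b$ and the volume density at $x$ produces further errors $O(k^{-1/2})$ times a polynomial in $R$ times a Gaussian. Integration over $\zeta$ yields the first relation. The second one follows from $\sqrt k\exp_{x'}^{-1}x=-\xi+O(k^{-1/2}|\xi|^2)$.

For the third relation note that $\sqrt k\exp_{sx}^{-1}(sx')=Ds\,\xi+O(k^{-1/2}|\xi|^2)$. The image under $s$ of the geodesic from $x'$ to $x$ and the geodesic from $sx'$ to $sx$ bound a surface of area $O(k^{-3/2}|\xi|^3)$. So by (\ref{pre}) $\hat sP_{xx'}\hat s^{-1}$ and $P_{sx,sx'}$ differ by a phase $O(k^{-c}(1+|\xi|)^3)$.

Equation (\ref{norm}) follows from $\int p_J(\xi)^2d\xi=1$. The kernel of the commutator with $f$ contains the additional factor $f(x)-f(x')=O(k^{-1/4}|\xi|)$.
\QED

\section{The Maslov cocycle and the matrix approximation}

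The operator $\Op(p_J)$ is close to a projection of finite rank. Since $G$ moves $J$, the operators $W(s)$ have to be corrected before they preserve its range, as in \cite{Zelditch}. The corrected operators satisfy the relations only up to phases which vary over $M$. We remove these phases by means of (G3) and (G4).

We recall some facts on a single fibre \cite[Chapters 1 and 4, Appendix A]{Folland}. The Weyl transform turns (\ref{twisted}) into the product and the adjoint of operators. It turns $p_J$ into the projection onto a Gaussian unit vector $\psi_J$. In the Bargmann model in which $\psi_{J_0}=1$, every $\psi_J$ is a multiple of a function $u\mapsto\exp(\frac12u^TZu)$ with $Z$ symmetric and $\Vert Z\Vert<1$. Two such functions have the scalar product $\det(1-\bar Z_1Z_2)^{-1/2}\neq0$. Consequently the symbols
\[
p(J_0,J_1):=|\langle\psi_{J_0},\psi_{J_1}\rangle|^{-1}\,p_{J_0}\,\natural\,p_{J_1}
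\]
satisfy $p(J_0,J_0)=p_{J_0}$, $p(J_0,J_1)^*=p(J_1,J_0)$ and
\begin{equation}\label{maslov}
p(J_0,J_1)\,\natural\,p(J_1,J_2)=e^{i\mu(J_0,J_1,J_2)}\,p(J_0,J_2)\,,\qquad
\mu(J_0,J_1,J_2)=-\tfrac12\,\mathrm{Im}\,\mathrm{tr}\log(1-\bar Z_1Z_2)\,.
\end{equation}
The function $\mu$ is smooth and $|\mu|\leq n\pi/4$. It is the only continuous choice of the phase which vanishes on the diagonal, and hence it is invariant under linear symplectic maps. Associativity shows that it is a cocycle modulo $2\pi$, and by connectedness it is a real cocycle. Thus
\[
\mu(\gamma,\gamma'):=\mu(J,\gamma J,\gamma\gamma'J)\in C^\infty(M,\RR)
\]
is a bounded normalized $2$-cocycle of $G$ with values in $E:=L^2(M,\RR)$.

For a positive word $w=s_1\cdots s_m$ and for $\eta=(\eta_s)\in E^\Gen$ put
\begin{equation}
\mu_w:=\sum_{i=2}^m\mu(s_1\cdots s_{i-1},s_i)\,,\qquad(d\eta)_w:=\sum_{i=1}^ms_1\cdots s_{i-1}\,\eta_{s_i}\,.
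\end{equation}

\begin{lemma}\label{primitive}
There are smooth real functions $\eta_s$, depending on $k$, such that $\Vert\eta_s\Vert_{C^1}=O(k^{1/4})$ and $\Vert\mu_r-(d\eta)_r\Vert_{L^2}=O(k^{-c})$ for all $r\in\Rel$.
\end{lemma}
\Proof We view $d$ as an operator $E^\Gen\to E^\Rel$ and show first that $\mathbf m:=(\mu_r)_r$ lies in its range. A normalized cocycle which is the coboundary of a function on $G$ has this property: restrict that function to $\Gen$. By (G4) the component of $\mu$ in $(E^G)^\perp$ is a coboundary. Also by (G4), $H^2_b(G,\RR)$ is one-dimensional. The rotation quasimorphism of the universal cover \cite{BargeGhys} is unbounded on $\langle z\rangle$, while $G$ has no nonzero homomorphism to $\RR$. Its coboundary therefore spans $H^2_b(G,\RR)$, and every bounded real $2$-cocycle on $G$ is an ordinary coboundary. We apply this to each coordinate of the component of $\mu$ in $E^G$. It follows that the corresponding component of $\mathbf m$ lies in $d(\RR^\Gen)\otimes E^G$.

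Next, the range of $d$ is closed. Otherwise there would be unit vectors $\eta^{(j)}\perp\ker d$ with $d\eta^{(j)}\to0$. They define a $1$-cocycle with values in an ultrapower of $E$, which is a coboundary by (G3). Then the distance from $\eta^{(j)}$ to the coboundaries tends to zero along the ultrafilter. This is impossible, since coboundaries lie in $\ker d$.

Thus $dd^*$ is bounded below on the range of $d$. For a small fixed $t>0$ the vectors
\[
\eta^{(j)}:=t\sum_{i<j}d^*(1-t\,dd^*)^i\,\mathbf m
\]
satisfy $\Vert\mathbf m-d\eta^{(j)}\Vert=\Vert(1-t\,dd^*)^j\mathbf m\Vert\leq Ce^{-cj}$. The operators $d$ and $d^*$ are finite matrices over $\ZZ[G]$. So the $\eta^{(j)}_s$ are smooth, with $C^1$-norm at most $e^{Cj}$. It remains to choose $j$ as the integer part of a small multiple of $\log k$.
\QED

\begin{definition}
A matrix approximation of $G$ is a sequence of homomorphisms $U$ from the free group on $\Gen$ to unitary groups $\Un(D)$, with $D\to\infty$, such that $\hs{U(r)-1}=O(D^{-c})$ for all $r\in\Rel$.
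\end{definition}

\begin{proposition}\label{quantize}
For every action of $G$ on a compact symplectic manifold $M$ of positive dimension there is a matrix approximation with the following property. If $w$ is a positive word with $\hs{U(w)-1}\to0$, then $w$ acts on $M$ as the identity.
\end{proposition}
\Proof By lemma \ref{calculus} the self-adjoint part $H$ of $\Op(p_J)$ satisfies $H^2\approx H\approx\Op(p_J)$. Its spectral projection $\Pi$ for $[\frac12,\infty)$ obeys $|\Pi-H|\leq2|H^2-H|$, so that $\Pi\approx\Op(p_J)$. According to (\ref{norm}) the rank of $\Pi$ is $D=k^n(\mathrm{vol}\,M+o(1))$. On the range of $\Pi$ the norms $\hs{\cdot}$ and $\Vert\cdot\Vert_{(k)}$ are therefore uniformly equivalent.

With $\eta$ from lemma \ref{primitive} we define
\[
V(s):=e^{-i\eta_s}\,\Op\bigl(p(J,sJ)\bigr)\,W(s)\,.
\]
Lemma \ref{calculus} gives $\Pi V(s)\Pi\approx V(s)$ and $V(s)V(s)^*\approx\Pi$. Polar decomposition of $\Pi V(s)\Pi$ then provides a unitary operator $U(s)$ on the range of $\Pi$ which, extended by zero, satisfies $U(s)\approx V(s)$. Let $w$ be a fixed positive word representing $\gamma\in G$. Induction on its length, using lemma \ref{calculus} and (\ref{maslov}), shows that
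\begin{equation}\label{word}
U(w)\approx e^{i(\mu_w-(d\eta)_w)}\,\Op\bigl(p(J,\gamma J)\bigr)\,W(w)\,.
\end{equation}
For a relator $r$ we have $W(r)=1+O(k^{-c})$ in operator norm by (\ref{pre}). Lemma \ref{primitive} and (\ref{norm}) now give $U(r)\approx\Pi$, so that $U$ is a matrix approximation.

For a fixed smooth function $f$ equation (\ref{word}) implies $U(w)f\approx(\gamma f)U(w)$. If $\hs{U(w)-1}\to0$, it follows that $\Vert(f-\gamma f)\Op(p_J)\Vert_{(k)}\to0$. By (\ref{norm}) we get $\gamma f=f$ for all $f$, that is, $\gamma$ acts trivially.
\QED

\section{Rational spectra}

In this section $U$ is an arbitrary matrix approximation of $G$. In a genuine finite-dimensional representation the eigenvalues of an elementary element are roots of unity, as a consequence of the commutator relations (see \cite{Steinberg}). We prove an approximate version of this fact, and we show that the large prime factors of the orders do not depend on the elementary element.

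Put
\begin{equation}
\ell:=\log D\,,\qquad Q:=D^2\,,\qquad T:=2\lceil\exp(\ell^4)\rceil\,.
\end{equation}
A quantity is called moderate if it is $O(\ell^A)$ for some $A$, and negligible if it is $O(\ell^{-A})$ for all $A$. For $\gamma\in G$ let $U(\gamma)$ be the value of $U$ on a chosen shortest word for $\gamma$. By (G2) the values of $U$ on two words of moderate length which represent the same element differ negligibly in $\hs{\cdot}$. By (G1) $e_{ij}^m$ has moderate length as long as $|m|$ is bounded by a fixed power of $T$.

Two resolutions $(P_a)$ and $(P'_b)$ determine a probability distribution $\tau(P_aP'_b)$ on the pairs $(a,b)$, with marginals $\tau(P_a)$ and $\tau(P'_b)$. If the index sets agree, then
\begin{equation}\label{agree}
\sum_a\hs{P_a-P'_a}^2=2\,\mathrm{Prob}(a\neq b)\,.
\end{equation}
For $A=\sum_ae^{2\pi i\theta_a}P_a$ and $A'=\sum_be^{2\pi i\theta'_b}P'_b$ the number $\hs{A^m-A'^m}^2$ is the expectation of $2-2\cos2\pi m(\theta_a-\theta'_b)$. If $\Vert\theta\Vert\geq1/K$, the mean of $\cos2\pi m\theta$ over $1\leq m\leq K$ is at most $\frac12$. Hence
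\begin{equation}\label{compare}
\mathrm{Prob}\bigl(\Vert\theta_a-\theta'_b\Vert\geq1/K\bigr)\leq\max_{1\leq m\leq K}\hs{A^m-A'^m}^2\,.
\end{equation}

The next lemma is a local variant of the dilation argument of Gowers and Hatami \cite{GowersHatami}. It uses the following theorem of de la Salle \cite[Theorem 1.2]{Salle}. If $F_a\geq0$, $\sum_aF_a=1$ and $\sum_a\tau(F_a^2)>1-\epsilon$, then there is a resolution $(P_a)$ with $\sum_a\hs{F_a-P_a}^2<9\epsilon$. On $\ZZ^2$ we use the maximum norm.

\begin{lemma}\label{round}
Let $K$ be a positive integer and let $u:\ZZ^2\to\Un(D)$ satisfy $\hs{u(m)u(m')-u(m+m')}\leq\delta$ for $|m|,|m'|\leq K^4$. Then there are commuting unitary matrices $A,B$ with
\[
\hs{u(m)-A^{m_1}B^{m_2}}^2\leq C(\delta+1/K)\qquad\mbox{for }|m|\leq K\,,
\]
where $C$ is an absolute constant.
\end{lemma}
\Proof Put $\delta':=\delta+2/K$. Define an isometry $V:\CC^D\to l^2(\ZZ^2,\CC^D)$ by $(V\xi)(j):=K^{-4}u(j)\xi$ for $j\in\{1,\dots,K^4\}^2$, and by zero for other $j$. If $S_m$ is the shift $(S_mf)(j)=f(j+m)$, then
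\[
\hs{V^*S_mV-u(m)}\leq\delta'\qquad\mbox{for }|m|\leq K^3\,.
\]
Let $F$ be the compression by $V$ of the joint spectral measure of the shifts on $(\RR/\ZZ)^2$. Then $\nu(d\theta,d\theta'):=\tau(F(d\theta)F(d\theta'))$ is a probability measure, and for $|m|\leq K^3$
\[
\int\cos\bigl(2\pi m\cdot(\theta-\theta')\bigr)\,d\nu=\hs{V^*S_mV}^2\geq1-2\delta'\,.
\]
Averaging over $m$ along each axis shows that, outside a set of measure $8\delta'$, both coordinates of $\theta-\theta'$ are within $K^{-3}$ of zero. A randomly translated grid of squares $I_a$ of side $K^{-2}$ separates such a pair with probability at most $2/K$. So for some grid the matrices $F_a:=F(I_a)$ satisfy $\sum_a\tau(F_a^2)\geq1-9\delta'$.

De la Salle's theorem gives a resolution with $\sum_a\hs{F_a-P_a}^2=O(\delta')$, and expanding the squares we find $\sum_a\tau(P_aF_a)=1-O(\delta')$. Choose $\theta_a\in I_a$ and define $A^{m_1}B^{m_2}:=\sum_ae^{2\pi im\cdot\theta_a}P_a$. The probability measure $\tau(P_aF(d\theta))$ gives mass $1-O(\delta')$ to the event $\theta\in I_a$. For $|m|\leq K$ this yields
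\[
\tau\bigl((A^{m_1}B^{m_2})^*\,V^*S_mV\bigr)=\sum_a\int e^{2\pi im\cdot(\theta-\theta_a)}\,\tau(P_aF(d\theta))=1+O(\delta')\,.
\]
The same then holds with $u(m)$ in place of $V^*S_mV$, which is the assertion.
\QED

For $\theta\in\QQ/\ZZ$ let $\rho(\theta)$ be the largest divisor of the order of $\theta$ which has no prime factor $p\leq\ell^2$.

\begin{definition}
A rational model of an elementary element $e$ is a sequence of unitary matrices $A\in\Un(D)$ whose eigenvalues are roots of unity of order at most $Q$, such that
\[
\max_{|m|\leq T}\hs{U(e^m)-A^m}\longrightarrow0\,.
\]
Its level resolution $(P_\rho)$ consists of the projections onto the sums of the eigenspaces with eigenvalues $e^{2\pi i\theta}$, $\rho(\theta)=\rho$.
\end{definition}

We call two sequences of resolutions equivalent if $\sum_\rho\hs{P_\rho-P'_\rho}^2\to0$. Distinct points of order at most $Q$ are at least $Q^{-2}$ apart. So by (\ref{compare}) and (\ref{agree}) any two rational models of the same element have equivalent level resolutions.

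\begin{lemma}\label{level}
$e_{12}$ has a rational model, and its level resolution satisfies
\begin{equation}\label{almost}
\sum_\rho\hs{\,[U(s),P_\rho]\,}^2\longrightarrow0\qquad\mbox{for all }s\in\Gen\,.
\end{equation}
\end{lemma}
\Proof Let $e,f$ be two different elementary elements in the same row or in the same column. They commute, and there is an $h$, elementary or inverse to an elementary element, which commutes with $f$ and satisfies $h^te^mh^{-t}=e^mf^{tm}$. The same is true with $e$ and $f$ interchanged. Lemma \ref{round} with $K=T^3$ gives commuting $A,B$ such that $U(e^mf^{m'})=A^mB^{m'}+o(1)$ in $\hs{\cdot}$, uniformly for $|m|,|m'|\leq T^3$. Hence
\begin{equation}\label{shear}
U(h^t)A^mU(h^t)^*=(AB^t)^m+o(1)\,,\qquad U(h^t)B^mU(h^t)^*=B^m+o(1)
\end{equation}
uniformly for $1\leq t\leq Q$ and $1\leq m\leq T^2$. We regard the joint eigenvalues $(e^{2\pi i\theta},e^{2\pi i\varphi})$ of $(A,B)$ as random variables, distributed according to $\tau$.

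By (\ref{compare}) and (\ref{shear}), for each $t\leq Q$ the point $\theta+t\varphi$ lies with probability $1-o(1)$ within $T^{-2}$ of one of the at most $D$ eigenangles of $A$. By Markov's inequality, with probability $1-o(1)$ this happens for more than $D$ of the $D^2$ values of $t$. Two of these values belong to the same eigenangle, so that $\Vert q\varphi\Vert\leq2T^{-2}$ for some $1\leq q\leq Q$. Thus $\varphi$ is within $2T^{-2}$ of a point of order at most $Q$. By symmetry the same holds for $\theta$. We move $\theta$ and $\varphi$ to these points, and we replace both by $0$ on the exceptional joint eigenspaces. For $|m|,|m'|\leq T$ this changes $A^mB^{m'}$ by $o(1)$. So $A$ and $B$ are now commuting rational models of $e$ and $f$, and (\ref{shear}) remains true for $m\leq Q^3$.

We compare the joint spectral resolution of $(A,B)$ with its conjugate by $U(h^t)$. Distinct points of orders at most $Q^2$ and $Q$ are at least $Q^{-3}$ apart. So (\ref{compare}), applied to both relations (\ref{shear}), shows that the distributions of $(\theta+t\varphi,\varphi)$ and $(\theta,\varphi)$ differ by $o(1)$ in total variation, uniformly in $t\leq Q$.

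Now fix $(\theta,\varphi)$, and let $p^j$ be the exact power of a prime $p>\ell^2$ in the order of $\varphi$, with $j\geq1$. If $p^j$ divides neither the order of $\theta+t\varphi$ nor that of $\theta+t'\varphi$, then it does not divide the order of $(t-t')\varphi$, and so $t\equiv t'$ modulo $p$. The proportion of such $t\leq Q$ is at most $2/p$, and there are at most $\log_2Q\leq3\ell$ primes to consider. Hence $\rho(\varphi)$ divides $\rho(\theta+t\varphi)$ for all but a proportion $6/\ell$ of the $t\leq Q$. Averaging over $t$ we conclude that $\rho(\varphi)$ divides $\rho(\theta)$ with probability $1-o(1)$. By symmetry $\rho(\theta)=\rho(\varphi)$ with probability $1-o(1)$. According to (\ref{agree}) the level resolutions of $e$ and $f$ are equivalent.

Any two elementary elements are joined by a chain of such pairs, so that all level resolutions are equivalent. Every $s\in\Gen$ involves at most two of the four indices and therefore commutes with some elementary element. If $A$ is a rational model of the latter, then so is $U(s)AU(s)^*$. Consequently $(U(s)P_\rho U(s)^*)$ is equivalent to $(P_\rho)$, which is (\ref{almost}).
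\QED

\section{The action of the centre}

On the range of each $P_\rho$ a power of $e_{12}$ of moderate length is nearly trivial, and we want to apply lemma \ref{short} there. The words which occur depend on $\rho$, and (\ref{almost}) is too weak to keep track of them. We first improve it by a random walk. A similar use of property (T) for approximate actions on finite sets is due to Kun \cite{Kun}.

\begin{lemma}\label{smooth}
There are matrices $E_\rho\geq0$ with $\sum_\rho E_\rho=1$ such that $\sum_\rho\hs{E_\rho-P_\rho}^2\to0$ and such that $\sum_\rho\hs{\,[U(s),E_\rho]\,}^2$ is negligible for all $s\in\Gen$.
\end{lemma}
\Proof The free group acts on matrices by conjugation through $U$. Then (\ref{laplace}) defines an operator $0\leq\Delta\leq1$ for the scalar product of $\hs{\cdot}$, and $1-\Delta$ is an average of unitary conjugations. In the group algebra of the free group the identity in (G3) holds up to a fixed linear combination of differences of words which are equal in $G$. Therefore
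\begin{equation}\label{gap}
\langle\Delta^2X,X\rangle\geq\lambda\langle\Delta X,X\rangle-O(D^{-c})
\end{equation}
uniformly for matrices $X$ of operator norm at most $1$. Put $P^{(j)}_\rho:=(1-\Delta)^jP_\rho$ and
\[
a_j:=\sum_\rho\langle\Delta P_\rho^{(j)},P_\rho^{(j)}\rangle=\frac1{4|\Gen|}\sum_{s,\rho}\hs{\,[U(s),P^{(j)}_\rho]\,}^2\,.
\]
We apply (\ref{gap}) to $X=\sum_\rho\pm P^{(j)}_\rho$ and average over the signs. Since $\Delta(1-\Delta)^2\leq\Delta-\Delta^2$, this gives $a_{j+1}\leq(1-\lambda)a_j+O(D^{-c})$, and hence $a_j\leq(1-\lambda)^ja_0+O(D^{-c})$. For $j=\lceil\ell\rceil$ this is negligible, and we take $E_\rho:=P^{(j)}_\rho$. Finally $\sum_\rho\hs{P_\rho^{(i+1)}-P_\rho^{(i)}}^2\leq a_i$, so that by (\ref{almost})
\[
\Bigl(\sum_\rho\hs{E_\rho-P_\rho}^2\Bigr)^{1/2}\leq\sum_{i<j}\sqrt{a_i}\leq C\sqrt{a_0}+O(\ell D^{-c})\longrightarrow0\,.
\]
\QED

\begin{proposition}\label{centre}
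Let $U$ be a matrix approximation of $G$ and $w_0$ a fixed word representing $z^2$. Then $\hs{U(w_0)-1}\to0$.
\end{proposition}
\Proof Write $e:=e_{12}$, and let $A$, $P_\rho$ and $E_\rho$ be as in lemmas \ref{level} and \ref{smooth}. For a word $w$ put
\[
[w]_\rho:=\hs{(U(w)-1)E_\rho}\,,\qquad\kappa_\rho:=\sum_{s\in\Gen}\hs{\,[U(s),E_\rho]\,}+\sum_{r\in\Rel}[r]_\rho\,.
\]
Because of $\sum_\rho E_\rho^2\leq1$ we have $\sum_\rho[r]_\rho^2\leq\hs{U(r)-1}^2$. So $\sum_\rho\kappa_\rho^2$ is negligible. Unitary invariance and the triangle inequality give
\begin{equation}\label{length}
[w^{-1}]_\rho=[w]_\rho\,,\qquad[ww']_\rho\leq[w]_\rho+[w']_\rho\,,\qquad[vwv^{-1}]_\rho\leq[w]_\rho+2|v|\kappa_\rho\,.
\end{equation}
Together with (G2) this shows that
\begin{equation}\label{local}
\hs{(U(w)-U(w'))E_\rho}\leq\ell^C\kappa_\rho
\end{equation}
whenever $w$ and $w'$ have moderate length and represent the same element. These words are allowed to depend on $\rho$.

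Let
\[
N_\rho:=\rho\prod_{p\leq\ell^2}p^{\lfloor\log_pQ\rfloor}\,,
\]
the product being taken over primes. For large $D$ we have $2\leq N_\rho\leq Q^{1+\ell^2}\leq T/2$. By construction $A^{N_\rho}P_\rho=P_\rho$. With $X_m:=U(e^m)-A^m$ and $1\leq m\leq T/2$ we obtain from (\ref{local})
\begin{align*}
[e^{N_\rho}]_\rho&\leq\ell^C\kappa_\rho+\hs{(U(e^{m+N_\rho})-U(e^m))E_\rho}\\
&\leq\ell^C\kappa_\rho+2\hs{E_\rho-P_\rho}+\hs{X_{m+N_\rho}P_\rho}+\hs{X_mP_\rho}\,.
\end{align*}
We square, average over $m$ and sum over $\rho$. Up to a constant factor, each of the last two terms contributes at most
\[
\frac2T\sum_{m=1}^T\sum_\rho\hs{X_mP_\rho}^2=\frac2T\sum_{m=1}^T\hs{X_m}^2\longrightarrow0\,.
\]
Hence $\sum_\rho[e^{N_\rho}]_\rho^2\to0$.

Now we use lemma \ref{short} with $N=N_\rho$. All words involved have moderate length, so that (\ref{length}) and (\ref{local}) give $[w_0]_\rho\leq C[e^{N_\rho}]_\rho+\ell^C\kappa_\rho$. Thus $\sum_\rho[w_0]_\rho^2\to0$, and
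\[
\hs{U(w_0)-1}^2=\sum_\rho\hs{(U(w_0)-1)P_\rho}^2\leq2\sum_\rho[w_0]_\rho^2+8\sum_\rho\hs{E_\rho-P_\rho}^2\longrightarrow0\,.
\]
\QED

We can now prove the result announced in the introduction.

\begin{proposition}\label{main}
Let $g\geq4$, and let a subgroup $\Lambda$ of finite index in $G_g$ act smoothly on a nonempty compact manifold $M$. Assume that
\begin{enumerate}
\item[\rm(a)] $\Lambda$ preserves a symplectic form, or
\item[\rm(b)] $M$ is closed and $\Lambda$ preserves a contact structure and a smooth positive density.
\end{enumerate}
Then $z^2$ belongs to $\Lambda$ and acts as the identity. Conversely, every element of $G_g$ outside $\langle z^2\rangle$ acts nontrivially in some symplectic action on a complex projective space.
\end{proposition}
\Proof In case (a) we may assume $\dim M>0$, by taking the product with a sphere. The induced space $G_g\times_\Lambda M$ is a finite union of copies of $M$, on which $G\subseteq G_g$ acts symplectically. Let $U$ be the matrix approximation of proposition \ref{quantize} for this action, and let $w_0$ be a positive word for $z^2$. By proposition \ref{centre} we have $\hs{U(w_0)-1}\to0$, so that $z^2$ acts trivially on the induced space. This means that $z^2$ lies in $\Lambda$ and acts trivially on $M$.

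In case (b) let $\dim M=2m+1$. The nonzero covectors $\alpha$ which annihilate the contact hyperplanes form an invariant symplectic submanifold of $T^*M$. Each of them determines the density $|\alpha\wedge(d\alpha)^m|$ at its base point, independently of its extension to a local contact form. The quotient by the invariant density is a smooth invariant function, positive and homogeneous of degree $m+1$. The set on which it takes values in $[1,2]$ is a compact invariant symplectic manifold with boundary which projects onto $M$. So (a) applies.

An element outside $\langle z\rangle$ survives in a congruence quotient, and there is a finite quotient of $G_g$ in which $z$ has order two \cite{FunarPitsch}. Every finite group acts faithfully on some complex projective space, preserving the Fubini--Study form.
\QED

\section{Concluding Remarks}

For $g\geq4$ compact symplectic manifolds detect exactly the same elements of $G_g$ as finite sets do. The invariant structure is essential for this. The group $G_g/\langle z^m\rangle$ is a subgroup of the $m$-fold cover of $\Sp(2g,\RR)$. It acts faithfully and analytically on the compact quotient of this cover by the factor $AN$ of an Iwasawa decomposition, and hence by contact transformations on the cosphere bundle of that quotient. For $m\geq3$ proposition \ref{main} shows that it has no faithful action of type (a) or (b). In particular the invariant density in (b) cannot be omitted.

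The obstruction passes to other nonlinear lattices. For $p,q\geq4$ there is an embedding $\Sp_8\to\mathrm{SU}(p,q)$ defined over $\QQ$, because the Hermitian form associated with the symplectic form on $\QQ(i)^8$ is hyperbolic. It sends $z$ to a generator of $\pi_1(\mathrm{SU}(p,q))$, and it sends a subgroup of finite index in $\Sp(8,\ZZ)$ into $\mathrm{SU}(p,q;\ZZ[i])$. So the inverse image of the latter lattice in the universal cover has no faithful action of type (a) or (b) either.

Two cases remain open. We have not treated $g=2,3$: lemma \ref{short} uses four squares, and for $g=2$ the analogue of (G2) fails. Nor have we treated actions which only preserve a volume. The symplectic form is needed only in proposition \ref{quantize}, so that an analogue of this proposition for volume preserving actions would settle that case as well.

\end{document}
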